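\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[a4paper, margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem*{ThmMain*}{Theorem \ref{Thm_main}}
\newtheorem*{ThmInv*}{Theorem \ref{Thm_invariant}}
\newtheorem*{CorCount*}{Corollary \ref{Cor_count}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{thm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\SL}{\mathrm{SL}}
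\DeclareMathOperator{\Con}{Con}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{A CAT(0) group with continuum many asymptotic cones:\\
\Large Buildings, Patterns of lines and Arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Asymptotic cones go back to Gromov's work on groups of polynomial growth and received their general definition from van den Dries and Wilkie \cite{DW}. One divides the word metric of a finitely generated group by larger and larger constants and passes to a limit along an ultrafilter. The topology of the resulting space is one of the basic quasi-isometry invariants of the group.

For many groups the ultrafilter plays no role. This is the case for nilpotent groups by Pansu \cite{Pansu} and for hyperbolic groups by Dyubina and Polterovich \cite{DP}. Gromov asked in \cite[2.B]{Gromov} whether a finitely generated, or even a finitely presented, group can have non-homeomorphic cones. For finitely generated groups a first example was found by Thomas and Velickovic \cite{TV}. Dru\c{t}u and Sapir \cite{DS} then constructed one with continuum many cones.

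The finitely presented case is more delicate. Kramer, Shelah, Tent and Thomas \cite{KSTT} showed that a uniform lattice in $\SL_3(\R)$ has $2^{2^{\aleph_0}}$ cones up to homeomorphism if the continuum hypothesis (CH) fails, and only one if it holds. They also proved that under CH no finitely generated group has more than $2^{\aleph_0}$ cones. Without set theoretic assumptions, Ol'shanskii and Sapir \cite{OS} obtained a finitely presented group with two non-homeomorphic cones, and Osin and Ould Houcine \cite{OO} one with infinitely many. To our knowledge two questions have remained open. Can one prove in ZFC that some finitely presented group has continuum many cones? Can one prove in ZFC that some $\mathrm{CAT}(0)$ group has more than one?

We answer both questions affirmatively with a single example.

\subsubsection*{Counting cones}

Let $\Gamma$ be the group of unitary $4\times 4$ matrices of determinant one with entries in $\Z[i,\frac15]$. Put $\zeta=(2+i)/(2-i)$ and $\gamma=\mathrm{diag}(\zeta^{-3},\zeta,\zeta,\zeta)\in\Gamma$. Our group is obtained by adjoining one element that commutes with $\gamma$:
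$$
G=\langle\, \Gamma, t \mid t\gamma=\gamma t\,\rangle .
$$

\begin{ThmMain*}
The group $G$ acts properly and cocompactly on a three-dimensional $\mathrm{CAT}(0)$ complex, and is therefore finitely presented. It has at least $2^{\aleph_0}$ pairwise non-homeomorphic asymptotic cones.
\end{ThmMain*}

All these cones are contractible, so they cannot be told apart by their fundamental groups as in \cite{TV, DS, OS}. Combining our invariant with results of \cite{KSTT} and of Farah and Shelah \cite{FS} we find that $G$ has as many cones as a finitely generated group can have, whether or not CH holds.

\begin{CorCount*}
Up to homeomorphism $G$ has exactly $2^{\aleph_0}$ asymptotic cones if CH holds, and exactly $2^{2^{\aleph_0}}$ if CH fails.
\end{CorCount*}

\subsubsection*{Arithmetic in a cone}

Let $\Con_\omega(G,d)$ be the cone with ultrafilter $\omega$ and scaling sequence $d=(d_n)$. In the ultrapower of the non-negative integers consider the initial segment $\cN(\omega,d)$ of all elements that are bounded by a standard multiple of $d$. The topology of the cone remembers this segment together with its addition and its divisibility relation.

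\begin{ThmInv*}
If $\Con_\omega(G,d)$ and $\Con_{\omega'}(G,d')$ are homeomorphic, then the structures $(\cN(\omega,d),+,\mid\,)$ and $(\cN(\omega',d'),+,\mid\,)$ are isomorphic.
\end{ThmInv*}

The group $\Gamma$ is a uniform lattice in $\SL_4(\Q_5)$, so its cones are non-discrete affine buildings. By the topological rigidity theorem of Kleiner and Leeb \cite{KL} such a cone determines its projective space at infinity. Using this to extract a field from a cone is the idea of \cite{KSTT}; see also Kramer and Tent \cite{KT}. That field depends only on the ambient local field and knows nothing about the lattice. The purpose of the letter $t$ is to make the axes of the conjugates of $\gamma$ topologically visible. Their endpoints are rational of controlled height, and their cross-ratios generate a subring of an ultrapower of $\Z[\frac15]$. In this ring we find $\cN(\omega,d)$.

Several other ingredients have well known models. Kapovich and Leeb \cite{KaL} used separation arguments in the cone to recognize the pieces of a tree of spaces. Schwartz \cite{Schwartz} showed, in hyperbolic space, that a periodic pattern of geodesics remembers its lattice. That addition and divisibility encode arithmetic goes back to Robinson \cite{Robinson}. Expressing divisibility of exponents through divisibility in a ring is a standard device in work on Hilbert's tenth problem, compare \cite{Denef}.

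Section~\ref{Sec_prelim} recalls the necessary facts on cones and buildings, and Section~\ref{Sec_group} constructs the space on which $G$ acts. In Section~\ref{Sec_pieces} we show that homeomorphisms of cones respect the buildings and the distinguished lines in them. The ring is recovered in Section~\ref{Sec_infinity}, and the results stated above are proved in Section~\ref{Sec_arithmetic}.

\section{Cones and buildings}\label{Sec_prelim}

The material of this section is standard. Our reference for $\mathrm{CAT}(0)$ spaces and ultralimits is \cite{BH}.

\subsection{Asymptotic cones}

\begin{notation}\label{Not_omega}
Throughout, $\omega$ is a non-principal ultrafilter on the positive integers and $d=(d_n)$ is a strictly increasing sequence of positive integers. Sequences are identified if they agree for $\omega$-almost all $n$, and statements about their terms are meant to hold for $\omega$-almost all $n$. In particular $a_n=O(d_n)$ means that there is a constant $C$ with $|a_n|\leq Cd_n$ for $\omega$-almost all $n$, and $a_n=o(d_n)$ means that $\lim_\omega a_n/d_n=0$. Objects that belong to a second pair $(\omega',d')$ carry a prime.
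\end{notation}

\begin{definition}
Let $Z$ be a metric space with base point $o$. The \emph{asymptotic cone} $\Con_\omega(Z,d)$ is the metric space obtained from the set of sequences $(z_n)$ with $\dist(o,z_n)=O(d_n)$ and the pseudo-metric $\lim_\omega \dist(y_n,z_n)/d_n$. The \emph{limit} of a sequence of subsets $Z_n\subset Z$ is the set of points that have a representative with $z_n\in Z_n$.
\end{definition}

Quasi-isometric spaces have homeomorphic cones, and the cones of a $\mathrm{CAT}(0)$ space are $\mathrm{CAT}(0)$. A non-empty limit of geodesic lines is a geodesic line. Replacing $\omega$ by its image under $n\mapsto d_n$ one sees that every cone in our sense is isometric to one with scaling sequence $(n)$.

\subsection{The building of $\SL_4(\Q_5)$}

\begin{notation}\label{Not_building}
Let $v$ be the valuation of $\Q_5$ with $v(5)=1$. Denote by $X$ the Bruhat-Tits building of $\SL_4(\Q_5)$. Its vertices are the homothety classes of $\Z_5$-lattices in $\Q_5^4$, and we take the class $o$ of $L=\Z_5^4$ as base point. We scale the metric as follows: if two lattices have relative elementary divisors $5^{a_1},\ldots,5^{a_4}$ with $\sum a_j=0$, then their classes are at distance $(\sum a_j^2)^{1/2}$.

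The vertices of the building at infinity of $X$ are the subspaces $0\neq U\neq \Q_5^4$. The ray $r_U$ from $o$ to $U$ passes through the classes of the lattices
$$
L_s(U)=L+5^{-s}(U\cap L),\qquad s=0,1,2,\ldots,
$$
at a constant speed which depends only on $\dim U$. We write $\bX=\Con_\omega(X,d)$.
\end{notation}

We use the following results of Kleiner and Leeb, see \cite[Sections 1.2, 5 and 6]{KL}.

\begin{thm}\label{Thm_KL}
\begin{enumerate}
\item The cone $\bX$ is a Euclidean building whose Tits boundary $\partial\bX$ is a thick spherical building of type $A_3$. Non-empty limits of apartments are apartments. A limit of Weyl chambers based at $o$ is a Weyl chamber, and its faces are the limits of the faces of the same type.
\item Every homeomorphism $\bX\to\bX'$ is a homothety.
\end{enumerate}
\end{thm}

A thick building of type $A_3$ is the flag complex of a three-dimensional projective space \cite[Section 6]{Tits}. Hence the vertices of $\partial\bX$, together with a least and a greatest element, form a modular lattice of height four. We denote it by $\cP$, and we orient it so that limits of the rays $r_U$ with $\dim U=j$ end in elements of height $j$. A homothety $\bX\to\bX'$ induces an isomorphism of the buildings at infinity, and thus an isomorphism or an anti-isomorphism $\cP\to\cP'$.

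\section{The group and its model space}\label{Sec_group}

\subsection{A unitary lattice}

\begin{notation}\label{Not_Gamma}
Embed $\Q(i)$ in $\Q_5$ in such a way that $v(2+i)=1$ and $v(2-i)=0$. For $z\in\Q(i)$ the symbols $\bar z$ and $|z|$ always denote the complex conjugate and the complex absolute value, and $g^*$ is the conjugate transpose of a matrix $g$. Let
$$
\Gamma=\{g\in \SL_4(\Z[i,\tfrac15]) : g^*g=1\}\subset \SL_4(\Q_5).
$$
For $g\in\Gamma$ let $m(g)$ be the least integer $m\geq0$ such that $5^mg$ has entries in $\Z[i]$.
\end{notation}

The special unitary group of the standard Hermitian form over $\Q(i)$ is compact over $\R$ and isomorphic to $\SL_4$ over $\Q_5$. By the compactness criterion for $S$-arithmetic groups \cite[Section 5.4]{PR} the subgroup $\Gamma$ of $\SL_4(\Q_5)$ is discrete and cocompact. So it acts properly and cocompactly on $X$.

\begin{lemma}\label{Lem_height}
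For all $g\in\Gamma$ we have $m(g)\leq \dist(o,go)\leq 2m(g)$.
\end{lemma}
\begin{proof}
Let $5^{a_1},\ldots,5^{a_4}$ be the elementary divisors of $g$. The least valuation of an entry of $g$ is $\min a_j$, and that of an entry of $g^{-1}=g^*$ is $-\max a_j$. An element $z$ of $\Z[i,\frac15]$ lies in $5^{-m}\Z[i]$ if and only if both $v(z)$ and $v(\bar z)$ are at least $-m$. Therefore $m(g)=\max|a_j|$. Since $\sum a_j=0$ the claim follows.
\end{proof}

\begin{lemma}\label{Lem_entry}
Let $m\geq 0$ and $z\in 5^{-m}\Z[i]$ with $|z|\leq 1$. Then there exists $g\in\Gamma$ with upper left entry $g_{11}=z$ and $m(g)\leq m$.
\end{lemma}
\begin{proof}
The number $5^{2m}(1-|z|^2)$ is a non-negative integer. By Lagrange's four squares theorem there are $a,b\in5^{-m}\Z[i]$ with $|z|^2+|a|^2+|b|^2=1$. Let $I$ be the $2\times2$ identity matrix and put
$$
B=\begin{pmatrix} a&-\bar b\\ b&\bar a\end{pmatrix},\qquad
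g=\begin{pmatrix} zI&-B^*\\ B&\bar zI\end{pmatrix}.
$$
From $B^*B=BB^*=(|a|^2+|b|^2)I$ we get $g^*g=1$. As $zI$ commutes with $B$, we also have $\det g=\det(|z|^2I+BB^*)=1$.
\end{proof}

\subsection{Attaching strips}

\begin{notation}\label{Not_G}
Let $e_1,\ldots,e_4$ be the standard basis, $P_0=\langle e_1\rangle$ and $H_0=\langle e_2,e_3,e_4\rangle$. The rays $r_{P_0}$ and $r_{H_0}$ form a geodesic line $\ell$ in the $1$-skeleton of $X$. The element $\zeta=(2+i)/(2-i)$ satisfies $|\zeta|=1$ and $v(\zeta)=1$. Hence $\gamma=\mathrm{diag}(\zeta^{-3},\zeta,\zeta,\zeta)$ lies in $\Gamma$ and acts on $\ell$ as a non-trivial translation. Let
$$
G=\langle\, \Gamma, t \mid t\gamma=\gamma t\,\rangle
$$
and let $T$ be the Bass-Serre tree of this HNN extension. Its vertices are the cosets $g\Gamma$ with $g\in G$, and each coset $g\langle\gamma\rangle$ is an edge from $g\Gamma$ to $gt\Gamma$.
\end{notation}

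\begin{definition}\label{Def_Y}
The space $G\times_\Gamma X$ consists of one copy $X_u=gX$ of $X$ for each vertex $u=g\Gamma$ of $T$. For each edge $e=g\langle\gamma\rangle$ attach a flat strip $\ell\times[0,1]$ by gluing $(x,0)$ to $gx$ and $(x,1)$ to $gtx$. The resulting length space $Y$ is the \emph{model space} of $G$. We call the $X_u$ \emph{vertex spaces} and denote by $\ell_e$ the middle line $\ell\times\{\frac12\}$ of the strip belonging to $e$.
\end{definition}

Since $t$ commutes with $\gamma$, another representative of $g\langle\gamma\rangle$ only changes the parametrization of the strip by a translation. This is the equivariant gluing of \cite[II.11.18--11.21]{BH}. It shows that $Y$ is a three-dimensional $\mathrm{CAT}(0)$ complex on which $G$ acts properly and cocompactly, and that vertex spaces and strips are convex. In particular $\Con_\omega(G,d)$ is homeomorphic to
$$
\bY=\Con_\omega(Y,d).
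$$

\begin{remark}\label{Rem_Y}
The following properties are immediate from the construction.
\begin{enumerate}
\item Every point of $Y$ is within distance $\frac12$ of a vertex space. Collapsing the vertex spaces to vertices and the strips to edges defines a $1$-Lipschitz map $Y\to T$.
\item A path from $X_u$ to $X_w$ meets the vertex spaces and middle lines of all vertices and edges on the segment $[u,w]$ of $T$.
\item The line $\ell_e$ divides $Y$ into two sides. The \emph{signed distance} $s_e$, which equals $\dist(\cdot,\ell_e)$ on one side and $-\dist(\cdot,\ell_e)$ on the other, is $1$-Lipschitz.
\item Identify $X$ with the vertex space of the vertex $\Gamma$. The edges at this vertex are $g\langle\gamma\rangle$ and $gt^{-1}\langle\gamma\rangle$ with $g\in\Gamma$. In both cases the strip is attached to $X$ along $g\ell$.
\end{enumerate}
\end{remark}

\section{Pieces and seams}\label{Sec_pieces}

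The aim of this section is Proposition~\ref{Prop_homothety}, which replaces a homeomorphism of cones of $Y$ by a homothety of buildings that respects a pattern of lines.

\begin{definition}\label{Def_pieces}
For a sequence $u=(u_n)$ of vertices of $T$ let $\bX_u\subset\bY$ be the limit of the $X_{u_n}$. If it is non-empty we call it a \emph{piece}. For a sequence $e=(e_n)$ of edges let $\lambda_e$ be the limit of the $\ell_{e_n}$. If it is non-empty we call it a \emph{seam}, and a \emph{seam of $\bX_u$} if in addition $e_n$ is incident with $u_n$.

Given a seam $\lambda_e$, the functions $s_{e_n}/d_n$ induce a $1$-Lipschitz function $s_e:\bY\to\R$ with zero set $\lambda_e$. We say that $x,y\in\bY$ are \emph{separated} if $s_e(x)s_e(y)<0$ for some such $e$.
\end{definition}

Seams are geodesic lines, and the seams of a piece are contained in it. The sequences $(g_n)$ in $G$ with $\dist(o,g_no)=O(d_n)$ act on $\bY$ by isometries that respect pieces and their seams. This action is transitive on pieces, because $\Gamma$ acts cocompactly on $X$. So every piece is a translate of $\bX\subset\bY$.

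\subsection{Recognizing the pieces}

\begin{lemma}\label{Lem_between}
Let $x\in\bX_u\cap\bX_w$. If $c_n$ is a vertex and $e_n$ an edge of $[u_n,w_n]$, then $x\in\bX_c$ and $x\in\lambda_e$. In particular, for $u\neq w$ the set $\bX_u\cap\bX_w$ is empty or contained in a geodesic line.
\end{lemma}
\begin{proof}
Represent $x$ by points of $X_{u_n}$ and also by points of $X_{w_n}$. The geodesics joining these representatives have length $o(d_n)$ and meet $X_{c_n}$ and $\ell_{e_n}$.
\end{proof}

\begin{lemma}\label{Lem_twoPoints}
Two points $x,y\in\bY$ which are not separated lie in a common piece.
\end{lemma}
\begin{proof}
Choose representatives $x_n$ and $y_n$ in vertex spaces. Fix $n$ and let $u^0,\ldots,u^k$ be the vertices of the segment in $T$ that leads from the vertex space of $x_n$ to that of $y_n$. For $1\leq j\leq k$ let $\alpha_j$ and $\beta_j$ be the distances of $x_n$ and $y_n$ from the middle line of the edge $[u^{j-1},u^j]$. Let $j$ be the largest index with $\alpha_j\leq\beta_j$, and put $j=0$ if there is none. Define $u_n=u^j$.

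The points $x_n$ and $y_n$ lie on different sides of each of these middle lines, and the geodesic $[x_n,y_n]$ crosses each of them. So any sequence of such lines converges to a seam. Since $x$ and $y$ are not separated, the smaller of the two distances from such a line is $o(d_n)$.

If $j=0$ then $x_n\in X_{u_n}$. If $j>0$ then $\alpha_j=\min\{\alpha_j,\beta_j\}=o(d_n)$. In both cases $x\in\bX_u$. Similarly, either $j=k$ and $y_n\in X_{u_n}$, or $\beta_{j+1}=\min\{\alpha_{j+1},\beta_{j+1}\}=o(d_n)$. Hence $y\in\bX_u$.
\end{proof}

\begin{lemma}\label{Lem_onePiece}
Let $Z\subset\bY$ have more than one point. Assume that any two points of $Z$ lie in a subset of $Z$ homeomorphic to $\R^3$. Then $Z$ is contained in a piece.
\end{lemma}
\begin{proof}
Let $x\neq y$ be points of $Z$ and let $E\subset Z$ be a copy of $\R^3$ containing them. For each seam $\lambda_e$ the set $E\cap\lambda_e$ is homeomorphic to a subset of $\R$. A set of dimension at most one does not disconnect $\R^3$, see \cite[Theorem IV 4]{HW}. Therefore $s_e$ does not change sign on $E$. So $x$ and $y$ are not separated, and they lie in a common piece by Lemma~\ref{Lem_twoPoints}.

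For $z\in Z$ let $T_z$ be the set of all sequences $u$ with $z\in\bX_u$. We have just seen that these sets meet pairwise. By Lemma~\ref{Lem_between} each $T_z$ is convex, in the sense that together with $u$ and $w$ it contains every sequence of vertices $c_n\in[u_n,w_n]$. Three convex sets that meet pairwise have a common element, namely the termwise median of elements of the three pairwise intersections. As intersections of convex sets are convex, induction shows that any finitely many of the $T_z$ have a common element.

Now fix $x$, $y$ and $E$ as above. The points of $E$ equidistant from $x$ and $y$ disconnect $E$, so one of them, say $z$, is not the midpoint of $[x,y]$. Then $x$, $y$ and $z$ do not lie on a geodesic line. By Lemma~\ref{Lem_between} the set $T_x\cap T_y\cap T_z$ consists of a single element $u$. For every $p\in Z$ the set $T_p$ meets $T_x\cap T_y\cap T_z$ and hence contains $u$. Thus $Z\subset\bX_u$.
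\end{proof}

\subsection{Recognizing the seams}

\begin{lemma}\label{Lem_seams}
Consider the sets $\overline{W}\cap\bX$, where $W$ runs through the connected components of $\bY\setminus\bX$. The maximal ones among them are precisely the seams of $\bX$.
\end{lemma}
\begin{proof}
Let $W$ be a component and $y\in W$, represented by points $y_n$ in vertex spaces other than $X$. Let $e_n$ be the first edge on the way from the vertex $\Gamma$ to the vertex of $y_n$. The geodesic $[o,y_n]$ crosses $\ell_{e_n}$, so $\lambda_e$ is a seam of $\bX$. Choose the sign of $s_e$ such that $s_e\leq0$ on $\bX$ and $s_e(y)\geq 0$. Since $y\notin\bX$ we have $s_e(y)>0$. The function $s_e$ has no zero outside $\bX$, hence it is positive on $W$. It therefore vanishes on $\overline W\cap\bX$, which means that $\overline W\cap\bX\subset\lambda_e$.

Conversely let $\lambda_e$ be a seam of $\bX$. Suppose that $e_n=g_n\langle\gamma\rangle$ with $g_n\in\Gamma$. The strips of the edges $g_nt^j\langle\gamma\rangle$, $j\geq0$, fit together to a $1$-Lipschitz map
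$$
\varphi_n:\R\times[0,\infty)\to Y
$$
which maps $\R\times\{0\}$ isometrically onto $g_n\ell$. If $e_n=g_nt^{-1}\langle\gamma\rangle$ use the strips with $j\leq-1$ instead. In either case these edges form a geodesic ray in $T$, so $\dist(\varphi_n(a,b),X)\geq b$. Parametrize so that $\varphi_n(0,0)$ is the point of $g_n\ell$ closest to $o$. Then
$$
\varphi(a,b)=\big(\varphi_n(ad_n,bd_n)\big)
$$
is a continuous map to $\bY$ with $\varphi(\R\times\{0\})=\lambda_e$. The connected set $\varphi(\R\times(0,\infty))$ misses $\bX$, and the component $W$ containing it satisfies $\lambda_e\subset\overline W\cap\bX$.

No geodesic line is properly contained in another one. The two inclusions therefore prove the lemma.
\end{proof}

\begin{prop}\label{Prop_homothety}
If $\bY$ and $\bY'$ are homeomorphic, then there is a homothety $\bX\to\bX'$ which maps the set of seams of $\bX$ onto the set of seams of $\bX'$.
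\end{prop}
\begin{proof}
Let $h:\bY\to\bY'$ be a homeomorphism. Any two points of $\bX$ lie in an apartment, so $h(\bX)$ is contained in a piece by Lemma~\ref{Lem_onePiece}. After composing $h$ with an isometry we may assume $h(\bX)\subset\bX'$. For the same reason $h^{-1}(\bX')$ is contained in a piece. This piece contains $\bX$ and thus equals $\bX$ by Lemma~\ref{Lem_between}. Hence $h(\bX)=\bX'$. By Lemma~\ref{Lem_seams} the map $h$ matches the seams of $\bX$ with those of $\bX'$, and by Theorem~\ref{Thm_KL} its restriction to $\bX$ is a homothety.
\end{proof}

\section{The building at infinity}\label{Sec_infinity}

We now compute the cross-ratios of the ends of the seams. The main result of this section is Proposition~\ref{Prop_ring}.

\begin{notation}\label{Not_rings}
Inside the ultrapower of $\Q(i)$ define
\begin{align*}
K&=\{(a_n/b_n) : a_n\in\Z[i],\ b_n\in\Z\setminus\{0\},\ \log(|a_n|+|b_n|)=O(d_n)\},\\
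R&=\{(x_n) : (x_n)\text{ is bounded and } x_n\in5^{-m_n}\Z \text{ for some } 0\leq m_n=O(d_n)\}.
\end{align*}
Here boundedness refers to the usual absolute value. Then $K$ is a field and $R$ is a subring of $K$. Let $\Gamma_\omega$ be the group of all sequences $(g_n)$ in $\Gamma$ with $m(g_n)=O(d_n)$. The entries of a unitary matrix have absolute value at most one, so $\Gamma_\omega$ is a subgroup of $\SL_4(K)$. For a vector space $V$ we write $\cL(V)$ for its lattice of subspaces.
\end{notation}

\subsection{Subspaces of controlled height}

Let $U$ be a subspace of $K^4$ of dimension $1$, $2$ or $3$. The $n$-th terms of a basis of $U$ span a subspace $U_n$ of $\Q_5^4$ of the same dimension, and the sequence $(U_n)$ does not depend on the basis. The rays $r_{U_n}$ converge to a ray in $\bX$, whose end we denote by $\iota(U)$. By Theorem~\ref{Thm_KL} this defines a map
$$
\iota:\cL(K^4)\to\cP
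$$
which preserves order and height, where $0$ and $K^4$ are sent to the least and the greatest element.

\begin{lemma}\label{Lem_embedding}
The map $\iota$ is injective and preserves joins and meets.
\end{lemma}
\begin{proof}
Let $U\neq W$ be subspaces of the same dimension. Choose $x\in U$ and a linear form $f$ on $K^4$ with $f(W)=0$ and $f(x)\neq0$. After clearing denominators the terms $x_n$ and $f_n$ have coefficients in $\Z[i]$ of absolute value at most $5^{O(d_n)}$. So $z_n=f_n(x_n)$ is a non-zero Gaussian integer, and there is a positive integer $C$ with
$$
v(z_n)\leq v(z_n\bar z_n)\leq\log_5|z_n|^2\leq Cd_n.
$$
Put $s=(C+1)d_n$. The lattices $L_s(U_n)$ and $L_s(W_n)$ contain $L$ with the same index. Hence the exponents $a_j$ of their relative elementary divisors have sum zero. With $a=\max|a_j|$ we have $5^aL_s(U_n)\subset L_s(W_n)$. Now $5^{-s}x_n$ lies in $L_s(U_n)$, while $f_n$ maps $L_s(W_n)$ into $\Z_5$. Therefore $a-s+v(z_n)\geq0$, that is $a\geq d_n$. So the classes of the two lattices are at distance at least $d_n$, and the limits of $r_{U_n}$ and $r_{W_n}$ are different rays. In a $\mathrm{CAT}(0)$ space different rays with the same origin have different ends. Thus $\iota$ is injective.

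Next we show by induction on $\dim U$ that
\begin{equation}\label{Equ_join}
\iota(U+P)=\iota(U)\vee\iota(P)
\end{equation}
whenever $P$ is one-dimensional and not contained in $U$. Comparing heights, it is enough to prove $\iota(P)\not\leq\iota(U)$. This is clear for $U=0$. Otherwise let $U_0$ be a hyperplane of $U$. If $\iota(P)\leq\iota(U)$, then by induction $\iota(U_0+P)=\iota(U_0)\vee\iota(P)\leq\iota(U)$. Both sides have the same height and are therefore equal, which contradicts injectivity.

By (\ref{Equ_join}) the map $\iota$ preserves all joins. Both lattices are modular, so $\iota(U\cap W)$ and $\iota(U)\wedge\iota(W)$ have the same height. As the first is below the second they coincide.
\end{proof}

\begin{definition}
A \emph{marked pair} is a pair $(gP_0,gH_0)$ of subspaces of $K^4$ with $g\in\Gamma_\omega$. Its \emph{projection} is the projection of $K^4$ with image $gP_0$ and kernel $gH_0$. The \emph{cross-ratio} of two marked pairs with projections $\Pi_1$ and $\Pi_2$ is $\tr(\Pi_1\Pi_2)\in K$.
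\end{definition}

\begin{lemma}\label{Lem_ends}
The sets of ends of the seams of $\bX$ are precisely the sets $\{\iota(P),\iota(H)\}$, where $(P,H)$ is a marked pair.
\end{lemma}
\begin{proof}
By Remark~\ref{Rem_Y} the seams of $\bX$ are the limits of lines $g_n\ell$ with $g_n\in\Gamma$ and $\dist(o,g_n\ell)=O(d_n)$. Multiplying $g_n$ on the right by a power of $\gamma$ we can achieve $\dist(o,g_no)=O(d_n)$. By Lemma~\ref{Lem_height} this condition says that $g=(g_n)$ lies in $\Gamma_\omega$. The rays $g_nr_{P_0}$ and $r_{g_nP_0}$ have the same end, so they stay within distance $\dist(o,g_no)$ of each other. Hence the limit of the $g_nr_{P_0}$ ends in $\iota(gP_0)$. The same argument applies to $H_0$.
\end{proof}

\subsection{Recovering the ring}

\begin{lemma}\label{Lem_crossRatios}
The cross-ratios of marked pairs generate the additive group of $R$.
\end{lemma}
\begin{proof}
Let $\Pi$ be the projection of $(P_0,H_0)$. For $g_1,g_2\in\Gamma_\omega$ and $g=g_1^{-1}g_2$ we have
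$$
\tr(g_1\Pi g_1^{-1}\,g_2\Pi g_2^{-1})=g_{11}\,(g^{-1})_{11}=|g_{11}|^2 .
$$
So the cross-ratios are the numbers $|g_{11}|^2$ with $g\in\Gamma_\omega$. They lie in $R$, and $1$ is among them.

Every element of $R$ is the sum of a standard integer and an element $x$ with $0\leq x_n\leq1$. Write $x_n\in5^{-2m_n}\Z$ with $m_n=O(d_n)$. By the four squares theorem $x_n=|z_n|^2+|w_n|^2$ with $z_n,w_n\in5^{-m_n}\Z[i]$. Lemma~\ref{Lem_entry} shows that $(|z_n|^2)$ and $(|w_n|^2)$ are cross-ratios.
\end{proof}

\begin{remark}\label{Rem_projective}
We need two classical facts from projective geometry, compare \cite{Baer}. A \emph{frame} of $K^4$ consists of five one-dimensional subspaces, any four of which span $K^4$.
\begin{enumerate}
\item Let $\cL$ be a sublattice of $\cL(K^4)$ that contains a frame. Choose a basis $b_1,\ldots,b_4$ such that the frame consists of the $\langle b_j\rangle$ and $\langle b_1+\dots+b_4\rangle$. Then there is a subfield $F$ of $K$ such that $\cL$ consists of the subspaces defined over $F$ with respect to this basis. Indeed, von Staudt's constructions show that $F=\{x : \langle b_1+xb_2\rangle\in\cL\}$ is a field and that the points of $\cL$ are the $F$-rational ones. Furthermore every subspace is spanned by its one-dimensional intersections with coordinate subspaces.
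\item Let $V$ and $V'$ be four-dimensional vector spaces over fields $F$ and $F'$. By the fundamental theorem of projective geometry every isomorphism $\cL(V)\to\cL(V')$ is induced by a bijection $V\to V'$ which is semilinear with respect to an isomorphism $F\to F'$.
\end{enumerate}
\end{remark}

\begin{prop}\label{Prop_ring}
If $\bY$ and $\bY'$ are homeomorphic, then the rings $R$ and $R'$ are isomorphic.
\end{prop}
\begin{proof}
Let $\cL$ be the sublattice of $\cL(K^4)$ generated by the members of all marked pairs. The group $\Gamma$ contains the signed permutation matrices of determinant one. It also contains the Kronecker square of $\frac15\left(\begin{smallmatrix}3&-4\\4&3\end{smallmatrix}\right)$, whose first column has no zero entry. Hence $\cL$ contains a frame. By Remark~\ref{Rem_projective} we may identify $\cL$ with $\cL(V)$, where $V$ is the span of a basis of $K^4$ over a subfield $F$. The projections of marked pairs are defined over $F$, so their cross-ratios lie in $F$ and can be computed in $V$.

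By Lemmas~\ref{Lem_embedding} and \ref{Lem_ends} the map $\iota$ identifies $\cL$ with the sublattice of $\cP$ generated by the ends of the seams of $\bX$. The homothety of Proposition~\ref{Prop_homothety} therefore induces an isomorphism or anti-isomorphism $\psi:\cL(V)\to\cL(V')$ which matches the marked pairs, viewed as unordered pairs.

Suppose that $\psi$ is an isomorphism. Then it is induced by a $\sigma$-semilinear bijection $A:V\to V'$ for some isomorphism $\sigma:F\to F'$. If $\Pi$ is the projection of a marked pair, then $A\Pi A^{-1}$ is the projection of its image. So corresponding cross-ratios are related by $\sigma$.

If $\psi$ is an anti-isomorphism, compose it with the passage to annihilators. We obtain a $\sigma$-semilinear bijection $A$ from $V$ onto the dual space of $V'$. Let $(P,H)$ be a marked pair with projection $\Pi$, and let $(P',H')=(\psi(H),\psi(P))$ be its image. Then $A\Pi A^{-1}$ has the annihilator of $H'$ as its image and the annihilator of $P'$ as its kernel. So it is the transpose of the projection of $(P',H')$. Again corresponding cross-ratios are related by $\sigma$.

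In both cases the field isomorphism $\sigma$ maps the set of cross-ratios in $F$ onto the set of cross-ratios in $F'$. Lemma~\ref{Lem_crossRatios} gives $\sigma(R)=R'$.
\end{proof}

\section{Arithmetic in a cone}\label{Sec_arithmetic}

\subsection{The invariant}

\begin{definition}
Let $\cN=\cN(\omega,d)$ be the set of all sequences of non-negative integers $m_n=O(d_n)$, with termwise addition and termwise divisibility.
\end{definition}

\begin{thm}\label{Thm_invariant}
If $\Con_\omega(G,d)$ and $\Con_{\omega'}(G,d')$ are homeomorphic, then the structures $(\cN(\omega,d),+,\mid\,)$ and $(\cN(\omega',d'),+,\mid\,)$ are isomorphic.
\end{thm}
\begin{proof}
By Proposition~\ref{Prop_ring} it suffices to describe $(\cN,+,\mid\,)$ in terms of the abstract ring $R$.

An element of $R$ is non-negative if and only if it is a sum of four squares in $R$. This follows from Lagrange's theorem as in the proof of Lemma~\ref{Lem_crossRatios}. So the order of $R$ is determined by its ring structure.

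Let $M=\{5^{-m} : m\in\cN\}\subset R$. We claim that
\begin{equation}\label{Equ_M}
M=\{x\in R : 0<x\leq1 \text{ and every } y\in R \text{ with } 0\leq y\leq x \text{ lies in } xR\}.
\end{equation}
If $x=5^{-m}$ and $0\leq y\leq x$, then $5^my$ lies between $0$ and $1$ and its denominators divide those of $y$. Hence $y\in xR$. Conversely let $x$ belong to the right hand side. Write $x_n=a_n5^{-m_n}$ with a positive integer $a_n$ prime to $5$. Then $m_n\geq0$ since $x\leq1$, and $m_n=O(d_n)$ since $x\in R$. The condition applied to $y=5^{-m}$ gives $1/a_n\in\Z[\frac15]$. So $a_n=1$, which proves (\ref{Equ_M}).

The map $m\mapsto5^{-m}$ is an isomorphism from $(\cN,+)$ onto $(M,\cdot\,)$. It remains to express divisibility. For $k,m\in\cN$ with $k\neq0$ we have
$$
k\mid m\quad\Longleftrightarrow\quad 1-5^{-m}\in(1-5^{-k})R .
$$
Indeed, if $k_n$ divides $m_n$, then the quotient is the sum of the $5^{-jk_n}$ with $0\leq j<m_n/k_n$. It lies in $5^{-m_n}\Z$ and between $0$ and $\frac54$. Conversely, if the quotient lies in $\Z[\frac15]$, then $5^{k_n}-1$ divides $5^{m_n}-1$ in $\Z$, and hence $k_n$ divides $m_n$. Finally $0$ divides only itself.
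\end{proof}

\subsection{Proof of the main result}

\begin{notation}\label{Not_primes}
Let $p_1<p_2<\cdots$ be the prime numbers. From now on the scaling sequence is $d_n=p_1p_2\cdots p_n$, and $q$ denotes the element $(p_n)$ of $\cN(\omega,d)$.
\end{notation}

\begin{lemma}\label{Lem_q}
Every isomorphism $(\cN(\omega,d),+,\mid\,)\to(\cN(\omega',d),+,\mid\,)$ preserves the order, fixes the standard integers and maps $q$ to $q'$.
\end{lemma}
\begin{proof}
The order is determined by addition, and $1$ is the least non-zero element. This gives the first two assertions. Since $\cN$ is an initial segment of the ultrapower, an element has exactly two divisors in $\cN$ if and only if its terms are prime. We call these elements the primes of $\cN$.

Say that a prime $r$ of $\cN$ is \emph{small} if some non-zero $m\in\cN$ is divisible by all primes of $\cN$ that are at most $r$. Isomorphisms preserve this property, so it is enough to show that $q$ is the largest small prime.

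Taking $m=d$ we see that $q$ is small. Suppose that a prime $r>q$ is small, with $m$ as in the definition. Then $m_n$ is divisible by all prime numbers up to $r_n$, for otherwise a sequence of exceptions would be a prime of $\cN$ that is at most $r$ and does not divide $m$. Hence $m_n\geq d_np_{n+1}$. This contradicts $m_n=O(d_n)$.
\end{proof}

\begin{thm}\label{Thm_main}
The group $G$ acts properly and cocompactly on a three-dimensional $\mathrm{CAT}(0)$ complex, and is therefore finitely presented. It has at least $2^{\aleph_0}$ pairwise non-homeomorphic asymptotic cones.
\end{thm}
\begin{proof}
The complex is the space $Y$ of Definition~\ref{Def_Y}. Let $d$ be as in \ref{Not_primes}. For a non-principal ultrafilter $\omega$ put
$$
\tau(\omega)=\lim\nolimits_\omega p_n\in\Z_2^\times,
$$
the limit being taken in the compact space of $2$-adic integers. Let $j$ and $0\leq c<2^j$ be standard integers. Then $\tau(\omega)\equiv c$ modulo $2^j$ if and only if $q=2^jx+c$ for some $x\in\cN(\omega,d)$. By Theorem~\ref{Thm_invariant} and Lemma~\ref{Lem_q} the number $\tau(\omega)$ thus depends only on the homeomorphism type of $\Con_\omega(G,d)$.

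Now let $u\in\Z_2^\times$ be arbitrary. The sets $\{n : p_n\equiv u \bmod 2^j\}$, $j\geq1$, are nested, and they are infinite by Dirichlet's theorem. So they all belong to some non-principal ultrafilter $\omega$, which then satisfies $\tau(\omega)=u$. As $\Z_2^\times$ has cardinality $2^{\aleph_0}$ the theorem is proved.
\end{proof}

\begin{corollary}\label{Cor_count}
Up to homeomorphism $G$ has exactly $2^{\aleph_0}$ asymptotic cones if CH holds, and exactly $2^{2^{\aleph_0}}$ if CH fails.
\end{corollary}
\begin{proof}
Under CH a finitely generated group has at most $2^{\aleph_0}$ cones up to isometry \cite{KSTT}, so the claim follows from Theorem~\ref{Thm_main}.

Assume that CH fails. Farah and Shelah \cite{FS} showed that a sequence of finite linear orders whose lengths tend to infinity then has $2^{2^{\aleph_0}}$ non-isomorphic ultraproducts with respect to non-principal ultrafilters. The interval $[0,q]$ in $\cN(\omega,d)$ is the ultraproduct of the orders $\{0,1,\ldots,p_n\}$. By Theorem~\ref{Thm_invariant} and Lemma~\ref{Lem_q} its order type depends only on the homeomorphism type of the cone. So there are at least $2^{2^{\aleph_0}}$ types. This is also the number of all pairs $(\omega,d)$.
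\end{proof}

\begin{remark}
Sending $t$ to $1$ retracts $G$ onto $\Gamma$, and every finite subgroup of $G$ is conjugate into $\Gamma$. The preimage of a torsion-free normal subgroup of finite index in $\Gamma$ is therefore torsion-free. It has the same cones as $G$ up to homeomorphism. So Theorem~\ref{Thm_main} and Corollary~\ref{Cor_count} also hold for the fundamental group of a compact non-positively curved complex of dimension three.
\end{remark}

\subsection{Two open problems}

Dimension three enters in Lemma~\ref{Lem_onePiece}, where a seam must not be able to disconnect an apartment. We do not know whether Theorem~\ref{Thm_main} has an analog for two-dimensional complexes or for cube complexes.

A non-uniform lattice such as $\SL_n(\Z)$, $n\geq3$, comes with a natural arithmetic pattern, namely its family of cusps. It would be interesting to know whether this pattern is visible in the topology of the cones, and whether $\SL_n(\Z)$ itself has continuum many of them.

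\end{document}
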